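\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[a4paper, total={6.2in, 9in}, centering]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}

\title[Generic nondegeneracy of singularities]{Generic nondegeneracy of singularities in mean convex flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mean curvature flow of a generic mean convex hypersurface in $\R^{n+1}$ has finitely many singular points at its first singular time, and that each is spherical or a nondegenerate cylindrical singularity. For surfaces, a result of this kind is due to Sz\'ekelyhidi. We also prove that, for a generic ambient metric, a mean convex flow which becomes extinct has only finitely many singular points during its whole existence. Both theorems hold in every dimension. The main tool is a localised comparison estimate for arrival times, which remains valid across the singular set.
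\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^{n+1}$ be a compact domain whose boundary has positive mean curvature. Under mean curvature flow, continued through singularities as a level set flow, $\partial K$ moves inward and sweeps out $K$ in finite time. White showed that the tangent flows at singular points are shrinking spheres and cylinders $\R^k\times S^{n-k}$ \cite{White00, White03, White15} (see also \cite{HK}). The singular set is rectifiable \cite{CM_singular}, but it need not be small. A thin torus of revolution collapses onto a circle, and Tsiamis has constructed flows with prescribed closed singular sets, for ambient metrics close to the Euclidean one \cite{Tsiamis}.

Such behaviour is expected to be unstable: a generic flow should have only isolated singularities (see \cite{CMP, SX, SWX}). The theory of generic flows begun in \cite{CM_generic, CCMS} removes tangent flows other than spheres and cylinders, but does not distinguish one cylindrical singularity from another. Sun and Xue introduced a notion of nondegeneracy for cylindrical singularities and showed that nondegenerate singularities are isolated \cite{SX}. Sun, Wang and Xue showed that the flow passes through them in the way that level sets pass through a critical point of a Morse function \cite{SWX}. The question is then whether nondegeneracy is generic.

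The closest earlier result is due to Sz\'ekelyhidi \cite{Sz}. He proved that for a generic closed surface in $\R^3$, which need not be mean convex, the singularities at the first singular time are spherical or nondegenerate. In that dimension the axis of a cylinder is a line. In higher dimensions a singularity can be degenerate in some directions and not in others, and cylinders of different dimensions can accumulate at one another. Two recent works address related questions. Bamler, Schulze and Wang approximate the arrival time by Morse functions \cite{BSW}, which are not required to be arrival times themselves. The preprint \cite{Components} concerns finiteness of the number of components of the singular set, and these components may be curves.

In this paper we prove generic nondegeneracy for mean convex flows in all dimensions. We do so at the first singular time when only the initial hypersurface is perturbed, and at all times when the ambient metric is perturbed.

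\subsection{Main results} Fix $n\geq2$. Let $(K,g)$ be a compact Riemannian $(n+1)$-manifold with strictly mean convex boundary, and suppose the level set flow $M_t$ of $\partial K$ becomes extinct in finite time. Define $u:K\to(-\infty,0]$ by $M_t=\{u=-t\}$, so that $u$ is minus the arrival time. This function is $C^{1,1}$, and its critical points are the singular points of the flow. At all other points it satisfies
    \begin{equation}\label{equation}
    \F_g[u]:=\Delta u-\frac{\nabla^2u(\nabla u,\nabla u)}{|\nabla u|^2}=1.
    \end{equation}
We call a critical point $x_0$ \emph{degenerate} if there is a smooth vector field $E$ such that $E(x_0)\neq0$ and
    \begin{equation}\label{degenerate}
    |E u|\leq C\dist(\cdot,x_0)^{3/2}
    \end{equation}
near $x_0$. Since $du$ is Lipschitz, this is a condition on the vector $E(x_0)$ alone. We will show that nondegenerate critical points are isolated, and that at the first singular time of a Euclidean flow they are spherical or nondegenerate in the sense of \cite{SX}.

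Let $\mathcal D$ be the space of compact domains in $\R^{n+1}$ with smooth, strictly mean convex boundary, equipped with the $C^\infty$ topology. This is a Baire space, so residual subsets are dense.

\begin{theorem}\label{euclidean}
For every $K$ in a residual subset of $\mathcal D$, the flow of $\partial K$ has finitely many singular points at its first singular time. Each of these is isolated in spacetime, and is either spherical or a nondegenerate cylindrical singularity in the sense of Sun and Xue.
\end{theorem}

Given a compact manifold with boundary $K$, let $\mathcal M(K)$ be the set of smooth metrics for which $\partial K$ is strictly mean convex and its flow becomes extinct in finite time. This set is open in the $C^\infty$ topology, because $2u$ is a viscosity subsolution of \eqref{equation} for all metrics near $g$.

\begin{theorem}\label{metric}
For every $g$ in a residual subset of $\mathcal M(K)$, all critical points of $u$ are nondegenerate. In particular, the flow has only finitely many singular points in spacetime.
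\end{theorem}

To our knowledge Theorem~\ref{euclidean} is new for $n\geq3$, and Theorem~\ref{metric} is new in every dimension. Neither theorem requires an entropy bound, two-convexity, or any restriction on the cylinders which occur.

We do not prove that the later singularities can be made nondegenerate by perturbing only the initial hypersurface in $\R^{n+1}$. The obstacle is confined to Proposition~\ref{perturbation}, where we use backward uniqueness for the adjoint of the linearised flow. We know this only while the flow is smooth.

\subsection{Examples} If $K\in\mathcal D$ then the Euclidean metric belongs to $\mathcal M(K)$. Theorem~\ref{metric} therefore has the following consequence.

\begin{corollary}
Every $K\in\mathcal D$ carries metrics, arbitrarily close to the Euclidean metric in $C^\infty$, for which the flow of $\partial K$ has only finitely many singular points.
\end{corollary}

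For another example, consider a thin tube around a round $S^k$ in $\R^{n+1}$, where $1\leq k\leq n-1$. Its flow becomes singular along a whole $k$-sphere. By Theorem~\ref{euclidean}, an arbitrarily small deformation of the tube replaces this sphere by a finite set.

\subsection{Localisation} The key step is to compare two solutions of \eqref{equation} near the axis of a cylinder, where we have no description of either flow. Our argument for this resembles a step in the proof of Lynch's Harnack inequality for noncompact hypersurfaces \cite{Lynch}. His maximum principle argument allows a choice of extension for a vector. The optimal extension involves $A^{-1}$, where $A$ is the second fundamental form, and this is unbounded. Lynch substitutes a regularised inverse. The substitute still produces a useful positive term, and scaling-invariant gradient estimates then bound the errors, so that the argument can be localised.

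A similar exchange occurs in our two-point maximum principle, where the optimal variation involves $(I-\sigma A)^{-1}$ for a small distance $\sigma$; see Remark~\ref{bounded choice}. The Harnack inequality itself is not used. Our two-point function is a sup-convolution over balls, a device familiar from Caffarelli's work on free boundaries \cite{Caffarelli}. The resulting estimate plays the role of the non-concentration estimates of Simon \cite{Simon} and Sun--Wang--Xue \cite{SWX}.

\subsection{Counting} The remainder of the proof resembles that of Sard's theorem. We construct solutions $u_a$, $a\in\R^{n+1}$, such that $u_a-u_{a'}$ is close to the linear function $(a-a')\cdot x$ near a singular point. This linear growth persists to smaller scales. It follows that $u_a$ and $u_{a'}$ cannot both look cylindrical about the same point down to scale $\lambda$, unless $|a-a'|\leq C\lambda^{1-\varepsilon}$. On the other hand, a degenerate point is surrounded by a long tube of points about which the flow looks cylindrical down to scale $\lambda$. There is not enough room for all of these tubes.

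The plan of perturbing by a linear mode, following it with a three-annulus lemma, and finishing with a covering argument is Sz\'ekelyhidi's \cite{Sz}. Using $n+1$ parameters and counting tubes lets us treat all cylinders and all partial degeneracies at once.

\section{The arrival time}

We write $g_0$ for the Euclidean metric and $B_r$ for the closed ball of radius $r$ about the origin. A \emph{cylinder} is a function on $\R^{n+1}$ which, in suitable orthonormal coordinates, has the form
    \[U(z,y)=\frac{|y|^2}{2m},\qquad (z,y)\in\R^k\times\R^{m+1},\quad k+m=n,\quad m\geq1.\]
The case $k=0$ is allowed. We call $\{y=0\}$ the axis, and put $\rho=|y|$ and $N_\varepsilon=\{\rho\leq\varepsilon\}$.

We use the following form of the structure theory for mean convex flows.

\begin{theorem}[\cite{White00, White03, White15, HK, HH, CM_arrival}]\label{structure}
Let $g\in\mathcal M(K)$.
\begin{enumerate}
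\item The function $u$ is $C^{1,1}$. Near each point where $du\neq0$ it is smooth and satisfies \eqref{equation}. Its critical points lie in the interior of $K$ and are the singular points of the flow.
\item Let $x_0$ be a critical point, and choose coordinates with $g(x_0)=g_0$. Every sequence $r\to0$ has a subsequence along which $r^{-2}(u(x_0+rx)-u(x_0))$ converges locally uniformly to a cylinder.
\end{enumerate}
\end{theorem}

For Euclidean domains this is stated in \cite{CM_arrival}, and the underlying structure theory was extended to general ambient manifolds in \cite{HH}. Up to sign, the components of $\nabla^2u$ are $A/H$, $\nabla H/H^2$ and $\partial_tH/H^3$. The $C^{1,1}$ bound thus expresses the estimates
    \[|A|\leq CH,\qquad|\nabla H|\leq CH^2,\qquad|\partial_tH|\leq CH^3.\]
We will not need to know how $C$ depends on $g$.

A function on a ball in $\R^{n+1}$ is called a \emph{$\Lambda$-solution} for the metric $g$ if it has the local properties listed in Theorem~\ref{structure} and satisfies $|D^2u|\leq\Lambda$ almost everywhere. Here $D$ denotes coordinate derivatives. This notion is preserved by adding constants and by the rescaling $u\mapsto r^{-2}u(p+r\,\cdot)$, $g\mapsto g(p+r\,\cdot)$. At a regular point, \eqref{equation} reads
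    \begin{equation}\label{frame}
    \sum_{i=1}^n\Big(D^2u(X_i,X_i)-Du\cdot\Gamma_g(X_i,X_i)\Big)=1,
    \end{equation}
where $\Gamma_g$ denotes the Christoffel symbols and $X_1,\dots,X_n$ is a $g$-orthonormal basis of $\ker du$.

We say that $u$ is \emph{$\delta$-cylindrical at $(p,r)$} if there is a cylinder $U$ such that
    \[|u(p+x)-u(p)-U(x)|\leq\delta r^2\qquad\text{for all }x\in B_r.\]
The cylinder may depend on $p$ and $r$.

Next we record a global comparison principle.

\begin{lemma}\label{comparison}
Let $u$ and $v$ arise from flows for metrics $g$ and $g'$, and suppose both are defined on $\{u\leq\ell\}$, where $\ell\leq0$. Let $J$ be a compact interval such that $g=g'$ on $\{u\notin J\}$. Suppose that for some $s\leq\frac14$ we have $(1-s)g\leq g'\leq(1+s)g$, and $|\F_{g'}[u]-1|\leq s$ wherever $du\neq0$. Then on $\{u\leq\ell\}$,
    \[|u-v|\leq\sup_{\{u=\ell\}}|u-v|+2s\,\big|J\cap[u,\ell]\big|.\]
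\end{lemma}
\begin{proof}
Let $\beta$ be a smooth function with $\beta(\ell)=\ell$, $\beta'>1$ everywhere, and $\beta'>1+2s$ on $J$. Suppose $\beta(u)-v$ has a local maximum in $\{u<\ell\}$. If $du\neq0$ there, then
    \[1=\F_{g'}[v]\geq\F_{g'}[\beta(u)]=\beta'\F_{g'}[u]>1,\]
which is absurd. So the point is critical for both functions. Blowing up along a common subsequence gives $\beta'U\leq V$, where $U$ and $V$ are cylinders with respect to $g$ and $g'$. If $U$ has rank $m+1$, then $V$ has rank at least $m+1$, so the eigenvalues of its Hessian are at most $1/m$. But the Hessian of $\beta'U$ has an eigenvalue larger than $1/m$ with respect to $g'$. This is again a contradiction.

The maximum of $\beta(u)-v$ is therefore attained on $\{u=\ell\}$. Letting $\beta'$ decrease to $1+2s\mathbf 1_J$ gives the upper bound for $u-v$. For the lower bound, argue in the same way at a minimum, with $0<\beta'<1$ everywhere and $\beta'<1-2s$ on $J$.
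\end{proof}

Taking $\ell=0$ and $J=u(K)$, we see that $u$ depends continuously on $g\in\mathcal M(K)$ in the uniform norm. Pulling back by diffeomorphisms close to the identity gives continuous dependence on $K\in\mathcal D$ as well.

\section{Localising the maximum principle}

In this section $c$ and $C$ are positive constants depending only on $n$ and $\Lambda$. The following lemma shows that the difference of two solutions cannot concentrate near the axis.

\begin{lemma}\label{localisation}
For each $\varepsilon\leq c$ there is an $\eta=\eta(n,\Lambda,\varepsilon)>0$ with the following property. Let $u$ and $v$ be $\Lambda$-solutions on $B_1$ for metrics $g$ and $g'$, and let $U$ be a cylinder. Suppose that $|u-U|\leq\eta$, that $\|g-g_0\|_{C^2}\leq\eta$, and that
    \[\mu:=\osc_{B_1}(u-v)+\|g-g'\|_{C^1}\leq\eta.\]
Then
    \[\sup_{B_{1/4}}(u-v)\leq\sup_{B_1\setminus N_\varepsilon}(u-v)+C\varepsilon\mu.\]
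\end{lemma}
\begin{proof}
We may assume $\mu>0$. Add a constant to $v$ so that the supremum on the right is zero. Then $u-v\leq\mu$ on $B_1$. If $\eta$ is small, interpolation with the Hessian bound gives
    \begin{equation}\label{small gradient}
    |Du|\leq C\varepsilon\qquad\text{on }B_{7/8}\cap N_{3\varepsilon}.
    \end{equation}

Fix $x_0\in B_{1/4}\cap N_\varepsilon$. Put $\varphi(x)=4\mu|x-x_0|^2$ and $\sigma=\kappa\mu$, where $\kappa=\kappa(n,\Lambda)\geq1$ will be chosen below. For small $\eta$ we have $\sigma\leq\varepsilon$. We maximise
    \[\Theta(x,\bar x)=u(\bar x)-v(x)-\varphi(x)\]
over pairs with $|\bar x-x|\leq\sigma$ and $x\in Q:=\{|x-x_0|\leq\frac12\}\cap N_{2\varepsilon}$. On $\partial Q$ we have $u-v-\varphi\leq0$. If the maximum is attained with $x\in\partial Q$, then \eqref{small gradient} yields
    \[(u-v)(x_0)=\Theta(x_0,x_0)\leq\max\Theta\leq C\varepsilon\sigma,\]
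as required. It remains to rule out a maximum $(x,\bar x)$ with $x$ in the interior of $Q$.

At such a maximum, $\bar x$ maximises $u$ over a closed ball which contains it. No cylinder is nonpositive on a half-space, so $\bar x$ is not a critical point. Put
    \[q=|Du(\bar x)|,\qquad\nu=Du(\bar x)/q,\qquad S=D^2u(\bar x)|_{\nu^\perp}.\]
Then $\bar x=x+\sigma\nu$, and the second derivative test on the sphere gives $\sigma S\leq qI$. Let $X_1,\dots,X_n$ be a $g(\bar x)$-orthonormal basis of $\nu^\perp$. By \eqref{frame} we have $\sum S(X_i,X_i)\geq\frac12$. Consequently
    \begin{equation}\label{sigma}
    \sigma\leq8nq,\qquad\sum_i|SX_i|^2\geq c.
    \end{equation}

Translating $x$ and $\bar x$ together shows that $Dv(x)=Du(\bar x)-D\varphi(x)$. Since $|D\varphi|\leq4\mu\leq32nq/\kappa$, for large $\kappa$ the point $x$ is regular for $v$. Moreover, the angle between $\nu^\perp$ and $\ker dv(x)$ is at most $C\mu/q$. Hence there is a $g'(x)$-orthonormal basis $X_1',\dots,X_n'$ of $\ker dv(x)$ such that
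    \[|X_i-X_i'|\leq C(\mu/q+\sigma).\]

Now move $x$ along a straight line with velocity $X_i'$. At the same time, move $(\bar x-x)/\sigma$ along a great circle with initial velocity $\zeta\in\nu^\perp$. The second derivative of $\Theta$ is nonpositive, so
    \begin{equation}\label{second variation}
    D^2u(X_i'+\sigma\zeta,X_i'+\sigma\zeta)-\sigma q|\zeta|^2\leq D^2v(X_i',X_i')+C\mu.
    \end{equation}
We choose
    \begin{equation}\label{choice}
    \zeta=\theta q^{-1}SX_i,\qquad\theta=(1+8n\Lambda)^{-1}.
    \end{equation}
By \eqref{sigma} we have $|\sigma\zeta|\leq C$. Replacing $X_i'$ by $X_i$ on the left of \eqref{second variation} therefore costs at most $C(\mu/q+\sigma)$. After this replacement, the left side is at least
    \[S(X_i,X_i)+\frac\sigma q\big(2\theta-8n\Lambda\theta^2-\theta^2\big)|SX_i|^2=S(X_i,X_i)+\frac{\theta\sigma}{q}|SX_i|^2.\]

We sum over $i$ and apply \eqref{frame} to both solutions. The two terms involving Christoffel symbols differ by at most $C(\mu/q+\sigma)$. Using \eqref{sigma}, we arrive at
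    \[c\,\sigma/q\leq C(\mu/q+\sigma),\qquad\text{that is,}\qquad c\kappa\leq C+C\kappa q.\]
These constants do not depend on $\kappa$. Fix $\kappa>2C/c$. By \eqref{small gradient} we have $Cq\leq c/2$ when $\varepsilon$ is small, and this is a contradiction.
\end{proof}

\begin{remark}\label{bounded choice}
In Euclidean space $S=A/H$ and $q=1/H$. The optimal choice in \eqref{second variation} is then essentially $\zeta=(I-\sigma A)^{-1}AX_i$. This is unbounded near focal points, where it would magnify the error $X_i-X_i'$ beyond control. The choice \eqref{choice} is $\zeta=\theta AX_i$. It retains the positive term $\theta\sigma|A|^2/H$, and its errors are bounded in terms of $\Lambda$. Compare the choice of extension in \cite[Remark~4.1]{Lynch}.
\end{remark}

The linearisation of \eqref{equation} at a cylinder is
    \[\mathcal L=\Delta_z+\frac m\rho\,\partial_\rho+\frac1{\rho^2}\Delta_{S^m}.\]
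In terms of the time $t=-\rho^2/2m$, the equation $\mathcal LW=0$ is the heat equation on the shrinking cylinder.

\begin{lemma}\label{limit}
Let $u_j$ and $v_j$ be $\Lambda$-solutions on balls which exhaust $\R^{n+1}$, for metrics $g_j,g_j'\to g_0$ in $C^{10}_{\mathrm{loc}}$. Suppose both sequences converge locally uniformly to the same cylinder $U$. Suppose also that $\mu_j\to0$, that $w_j=(u_j-v_j)/\mu_j$ is locally uniformly bounded, and that
    \[(g_j-g_j')/\mu_j\to f\,d\rho^2\quad\text{in }C^5_{\mathrm{loc}},\]
where $f$ is smooth and vanishes near the axis.
\begin{enumerate}
\item A subsequence of $w_j$ converges, locally uniformly away from the axis, to a solution of $\mathcal LW=f$.
\item If $f=0$ and $|W|\leq C(1+|x|)^{3/2}$, then $W$ is affine and the convergence is locally uniform on all of $\R^{n+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Hessian bound gives $u_j,v_j\to U$ in $C^1_{\mathrm{loc}}$. Away from the axis, the level sets are thus locally graphical mean curvature flows with bounded curvature. Interior estimates improve the convergence there to $C^5_{\mathrm{loc}}$.

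Subtract the equations for $u_j$ and $v_j$, changing first the Hessian, then the gradient, and then the metric. The result is
    \begin{equation}\label{linear}
    a_j^{\alpha\beta}D_{\alpha\beta}w_j+b_j\cdot Dw_j=\mu_j^{-1}\big(\F_{g_j'}[v_j]-\F_{g_j}[v_j]\big),
    \end{equation}
where $a_j$ is the inverse of the metric induced on the level sets of $u_j$. We have $b_j\to0$, because $D^2U$ has no mixed normal and tangential components. For the metric $g_0+\epsilon f\,d\rho^2$ one computes $\F[U]=(1+\epsilon f)^{-1}$, so the right side of \eqref{linear} tends to $f$.

Up to first order terms whose coefficients tend to zero, $a_j^{\alpha\beta}D_{\alpha\beta}$ equals $\Delta_{M_t}-\partial_t$ on the flow $M_t=\{u_j=-t\}$. Hence \eqref{linear} is uniformly parabolic on compact sets away from the axis, and (1) follows from the Schauder estimates.

For (2), expand $W$ in spherical harmonics on $S^m$. The coefficient of a harmonic of degree $l$ has the form $\rho^{d_l}h(z,t)$, where
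    \[d_l=\frac{l(l+m-1)}{m},\qquad\partial_th=\Delta_zh\quad\text{on }\R^k\times(-\infty,0).\]
On each set $\{t\leq t_0\}$ with $t_0<0$, the function $h$ is bounded by a multiple of $(1+|z|+|t|^{1/2})^{3/2}$. Interior estimates for the heat equation show that $h$ is affine in $z$ and independent of $t$. Now $d_0=0$, $d_1=1$, and $d_l>2$ for $l\geq2$. The growth bound forces $h$ to be constant when $l=1$, and to vanish when $l\geq2$. So $W$ is affine.

Finally, let $x_0$ lie on the axis. Rescale the ball $B(x_0,r)$ to unit size and apply Lemma~\ref{localisation}. Sending $j\to\infty$ and then $\varepsilon\to0$, we obtain
    \[\limsup_{j\to\infty}\sup_{B(x_0,r/4)}w_j\leq\sup_{B(x_0,r)}W.\]
Exchanging $u_j$ and $v_j$ gives the corresponding lower bound. Since $r$ is arbitrary and $W$ is continuous, the convergence is locally uniform.
\end{proof}

\section{Persistence of linear growth}

We now prove a three-annulus lemma for differences of solutions. A scale is called dyadic if it has the form $2^{-i}$ with $i\geq0$.

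\begin{proposition}\label{growth}
Given $\Lambda$ and $\varepsilon\in(0,\frac14)$, there are $\delta_0>0$ and $L<\infty$ with the following property. Let $u$ and $v$ be $\Lambda$-solutions on $B_1$ for metrics $g$ and $g'$ which are $\delta_0$-close to $g_0$ in $C^{10}$. Suppose both solutions are $\delta_0$-cylindrical at $(0,r)$ for all $r\in[\lambda,1]$. Put
    \[\omega(r)=\osc_{B_r}(u-v),\qquad s=\|g-g'\|_{C^5},\]
and suppose that for some dyadic $r_1\geq\lambda$,
    \begin{equation}\label{start}
    \omega(r_1)>Lr_1^{3/2}(\omega(1)+s).
    \end{equation}
Then for every dyadic $r\in[\lambda,r_1]$, the function $u-v$ is within $\varepsilon\omega(r)$ of an affine function on $B_r$, and
    \[\omega(r)\geq(r/r_1)^{1+\varepsilon}\omega(r_1).\]
\end{proposition}
\begin{proof}
Put $\Phi(r)=r^{-3/2}\omega(r)$. We call a dyadic scale $r$ good if $\Phi(r)>L(\omega(1)+s)$ and $\Phi(r)\geq\Phi(r')$ for all dyadic $r'\geq r$. Since $\omega(r)\leq\omega(1)$, a good scale satisfies $r\leq L^{-2/3}$.

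Let $\varepsilon'>0$. We claim that if $\delta_0$ is small and $L$ is large, then at every good scale $r\geq\lambda$ the function $u-v$ is within $\varepsilon'\omega(r)$ of an affine function on $B_r$. If not, take counterexamples with $\delta_0\to0$ and $L\to\infty$. Rescale them so that the good scale $r_j\to0$ becomes $1$, and normalise so that $u_j(0)=v_j(0)=0$. With $\mu_j=r_j^{-2}\omega(r_j)$, goodness gives
    \begin{equation}\label{growth bound}
    \osc_{B_1}(u_j-v_j)=\mu_j,\qquad|u_j-v_j|\leq C\mu_j(1+|x|)^{3/2},\qquad s_j/\mu_j\to0.
    \end{equation}

After passing to a subsequence, $u_j$ and $v_j$ converge locally uniformly to cylinders $U$ and $V$. In particular $\mu_j$ is bounded. By \eqref{growth bound} the quadratic form $U-V$ grows at most like $|x|^{3/2}$. So $U=V$, and hence $\mu_j\to0$. Lemma~\ref{limit} now shows that $(u_j-v_j)/\mu_j$ subconverges uniformly on $B_1$ to an affine function. This contradiction proves the claim.

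Choose $\varepsilon'\leq\varepsilon$ so that $\frac12-3\varepsilon'\geq2^{-1-\varepsilon}$. At a good scale $r\geq\lambda$, the claim implies
    \[\omega(r/2)\geq2^{-1-\varepsilon}\omega(r).\]
Thus $\Phi(r/2)\geq\Phi(r)$, and $r/2$ is also good. By \eqref{start}, a scale which maximises $\Phi$ among the dyadic scales in $[r_1,1]$ is good. The proposition follows by induction.
\end{proof}

As a first application, we compare a solution with its translates.

\begin{proposition}\label{isolated}
Let $0$ be a nondegenerate critical point of $u$, in coordinates with $g(0)=g_0$. For each unit vector $e$ put $\omega_e(r)=\osc_{B_r}\partial_eu$. Given $\varepsilon>0$, the following holds for all sufficiently small dyadic $r$ and all $e$: we have $\omega_e(r)>0$, and $\partial_eu$ is within $\varepsilon\omega_e(r)$ of an affine function on $B_r$. Moreover, $0$ is an isolated critical point.
\end{proposition}
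\begin{proof}
We may assume $\varepsilon<\frac14$. After a dyadic rescaling, $u$ is a $\Lambda$-solution on $B_2$ which is $\frac{\delta_0}2$-cylindrical at $(0,r)$ for all $r\leq1$, and $g$ is as close to $g_0$ in $C^{10}(B_2)$ as we wish. Since \eqref{degenerate} fails for $\partial_e$, there is a dyadic $r_e$ such that
    \[\omega_e(r_e)>Lr_e^{3/2}(\omega_e(1)+1).\]
This inequality is an open condition on $e$. By compactness we may choose the $r_e$ from a finite set.

Fix a dyadic $r\leq\min_er_e$. For small $h>0$, Proposition~\ref{growth} applies with
    \[v=u(\cdot+he),\qquad g'=g(\cdot+he),\qquad\lambda=r,\qquad r_1=r_e,\]
since $s\leq h$ and $\omega/h\to\omega_e$. Dividing its conclusions by $h$ and sending $h\to0$ proves the first assertion.

Now suppose $x$ is a critical point with $r/2<|x|\leq r$, where $r$ is small and dyadic. Let $E_1,\dots,E_n$ be an orthonormal basis of $x^\perp$. There is a unit vector $e$ which satisfies the $n$ linear conditions $\partial_eu(rE_i)=0$. The function $\partial_eu$ also vanishes at $0$ and $x$. Its affine approximation therefore has size at most $\varepsilon\omega_e(r)$ at these $n+2$ points, and hence at most $C(n)\varepsilon\omega_e(r)$ on $B_r$. This gives $\omega_e(r)\leq C(n)\varepsilon\omega_e(r)$, which is impossible for small $\varepsilon$.
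\end{proof}

\section{Construction of the perturbations}

A \emph{window} is a chart $\Psi:B_{1/\delta}\to K$ together with a scale $r_0>0$. When working in a window we write $g$ and $u$ for $r_0^{-2}\Psi^*g$ and $r_0^{-2}u\circ\Psi$, and we measure $u$ in these units on the rest of $K$ too. For Euclidean domains we only use the charts $\Psi(x)=p+r_0x$.

We say the window is \emph{$(\Lambda,\delta)$-controlled} if there is a cylinder $U$ such that, on $B_{1/\delta}$,
    \begin{equation}\label{window}
    \|g-g_0\|_{C^{10}}\leq\delta,\qquad|D^2u|\leq\Lambda,\qquad|u-u(0)-U|\leq\delta.
    \end{equation}
We say it is \emph{early} if $u$ has no critical points anywhere in $\{u\geq u(0)+1\}$.

\begin{proposition}\label{perturbation}
There is a constant $C_0=C_0(n,\Lambda)$ such that, given $r_1\in(0,1]$, the following holds for all small $\delta$. Consider one of these two situations:
\begin{enumerate}
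\item[(a)] $g\in\mathcal M(K)$, and the flow has a $(\Lambda,\delta)$-controlled window;
\item[(b)] $K\in\mathcal D$, and the flow has an early $(\Lambda,\delta)$-controlled window.
\end{enumerate}
Then there is a smooth family, parametrised by $a$ in a ball $P$ about $0\in\R^{n+1}$, which passes through the given data at $a=0$. In case (a) it consists of metrics $g_a\in\mathcal M(K)$ equal to $g$ on $B_{3/2}$, and in case (b) it consists of domains $K_a\in\mathcal D$. Whenever $a,a'\in P$ and the window is $(\Lambda,\delta)$-controlled for both $u_a$ and $u_{a'}$, we have
    \begin{equation}\label{two bounds}
    \osc_{B_{3/2}}(u_a-u_{a'})\leq C_0|a-a'|,\qquad\osc_{B_{r_1/2}}(u_a-u_{a'})\geq\tfrac14r_1|a-a'|.
    \end{equation}
\end{proposition}
\begin{proof}
Subtract the same constant from all of the solutions so that $u(0)=0$, and use the coordinates $(z,y)$ of $U$. Define
    \[h_a=e^{|y|^2/2m}\sum_{i=1}^ka_i\sin z_i+\sum_{i=1}^{m+1}a_{k+i}\,y_i.\]
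Then $\mathcal Lh_a=0$, and $h_a$ is bounded wherever $\rho$ is. Evaluating at $\pm re$ shows that
    \begin{equation}\label{model}
    \osc_{B_r}h_e\geq r\qquad\text{for }|e|=1,\ r\leq1.
    \end{equation}
Let $\chi(z)$ be a cutoff function, with derivatives bounded independently of $\delta$, which equals $1$ for $|z|\leq1/(4\delta)$ and vanishes for $|z|\geq1/(2\delta)$.

\emph{Case (a).} Let $\psi(\rho)$ be a cutoff function which equals $1$ for $\rho\leq2$ and vanishes for $\rho\geq3$. Put
    \[g_a=g+\chi\,\mathcal L(\psi h_a)\,d\rho^2.\]
The perturbation is supported in $\{2\leq\rho\leq3\}$. On its support we have $0\leq u_a\leq5$ and $|Du_a|+|D^2u_a|\leq C$, provided $P$ is small and the window is controlled for $u_a$. Lemma~\ref{comparison} applies with $J=[0,5]$ and $s=C|a-a'|$. It gives
    \begin{equation}\label{global bound}
    |u_a-u_{a'}|\leq C|a-a'|\quad\text{on }K,\qquad u_a=u_{a'}\quad\text{on }\{u_a\geq5\}.
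    \end{equation}
This proves the first bound in \eqref{two bounds}.

Suppose the second bound fails, for every choice of $P$, along a sequence of windows with $\delta\to0$. We may assume $k$ is fixed. Choose counterexamples $a_j\neq a_j'$ tending to zero so quickly that $u_{a_j}$ and $u_{a_j'}$ both converge to $U$. We may also assume $(a_j-a_j')/|a_j-a_j'|\to e$. By Lemma~\ref{limit}, the functions
    \[w_j=\frac{u_{a_j}-u_{a_j'}}{|a_j-a_j'|}\]
subconverge away from the axis to a solution of $\mathcal LW=\mathcal L(\psi h_e)$. By \eqref{global bound}, $W-\psi h_e$ is a bounded solution of the heat equation on the shrinking cylinder which vanishes at all sufficiently early times. So $W=\psi h_e$. In view of \eqref{model}, the oscillation of $w_j$ over $B_{r_1/2}$ exceeds $r_1/4$ for large $j$. This is a contradiction.

\emph{Case (b).} The flow is smooth up to and beyond the closed hypersurface $\Sigma=\{u=2\}$. A normal variation of $\partial K$ evolves by the Jacobi equation
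    \[\partial_t\phi=\Delta\phi+|A|^2\phi,\]
and the corresponding variation of $u$ is $-\phi/H$. The functions on $\Sigma$ which arise from smooth initial variations are dense in $C^0(\Sigma)$. Indeed, a measure which annihilates all of them generates a solution of the adjoint equation which vanishes on $\partial K$. By backward uniqueness for parabolic equations with smooth coefficients \cite{LM}, the measure is zero.

Extend $\chi h_a$ by zero to the part of $\Sigma$ outside the window. It is then continuous on $\Sigma$ and bounded by $C|a|$. Choose initial variations $\phi_1,\dots,\phi_{n+1}$ whose variations of $u$ are within $\delta$ of $\chi h_{e_1},\dots,\chi h_{e_{n+1}}$ on $\Sigma$. Let $\partial K_a$ be the normal graph of $\sum a_i\phi_i$. A smooth flow depends smoothly on its initial data. So, if $P$ is small,
    \begin{equation}\label{data}
    |u_a-u_{a'}-\chi h_{a-a'}|\leq C\delta|a-a'|\qquad\text{on }\{u_a=2\}.
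    \end{equation}
Lemma~\ref{comparison} with $s=0$ gives $|u_a-u_{a'}|\leq C|a-a'|$ on $\{u_a\leq2\}$. This set contains $B_{3/2}$, so the first bound in \eqref{two bounds} holds.

For the second bound, we argue by contradiction as before. The functions $w_j$ are uniformly bounded on $\{u_{a_j}\leq2\}$, and satisfy \eqref{linear} with zero right side. By \eqref{data}, their initial values on $\{u_{a_j}=2\}$ converge locally uniformly to $h_e$. Interior estimates, together with the usual barriers at the initial time, yield a bounded limit $W$ on $\{0<U\leq2\}$ such that $\mathcal LW=0$, and $W=h_e$ on $\{U=2\}$. Uniqueness for the heat equation gives $W=h_e$, and \eqref{model} again yields a contradiction.
\end{proof}

\section{Counting degenerate singularities}

We now prove Theorems~\ref{euclidean} and~\ref{metric}, apart from the comparison with the definition of Sun and Xue. Put
    \[\varepsilon=\frac1{10(n+1)}.\]
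For each integer $\Lambda\geq1$ we choose constants in the following order. First take $\delta_0$ and $L$ from Proposition~\ref{growth}, and $C_0$ from Proposition~\ref{perturbation}. Next fix a dyadic $r_1$ such that
    \begin{equation}\label{r1}
    \tfrac14r_1>LC_0r_1^{3/2}.
    \end{equation}
Finally, choose $\delta=\delta(\Lambda)\leq\min\{\delta_0/2,r_1/4,1/10\}$ so small that Proposition~\ref{perturbation} applies.

We use a countable family of windows with rational scales. For Theorem~\ref{metric}, the charts are those of a countable atlas composed with rational affine maps. For Theorem~\ref{euclidean}, they are the maps $p+r_0x$ with $p$ rational.

Given $\Lambda$, a window in this family, and an integer $N$, let $\mathcal B$ be the set of metrics (respectively, domains) with the following properties. The window is $(\Lambda,\delta)$-controlled, and there are a point $x\in B_\delta$ and a unit vector $e$ such that
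    \begin{equation}\label{bad}
    \begin{gathered}
    u\text{ is }\delta\text{-cylindrical at }(x,r)\text{ for all }r\leq1,\\
    |\partial_eu|\leq N|\cdot-x|^{3/2}\quad\text{on }B_3.
    \end{gathered}
    \end{equation}
Each set $\mathcal B$ is closed. Indeed, $u$ depends continuously on the data, and the Hessian bound turns uniform convergence into $C^1$ convergence in the window.

Every flow with a degenerate critical point $x_0$ belongs to some $\mathcal B$. To see this, choose coordinates with $g(x_0)=g_0$, and an integer $\Lambda$ which is more than twice the Hessian bound near $x_0$. By Theorem~\ref{structure} and \eqref{degenerate}, the required conditions hold with room to spare in every sufficiently small window centred at $x_0$. They therefore hold in a nearby window from our family.

In the Euclidean case, let $\mathcal B'\subset\mathcal B$ be the subset on which the window is early. It is relatively open, by the continuous dependence of smooth flows on their initial data. If $x_0$ occurs at the first singular time, then the window just constructed is early.

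\begin{lemma}\label{nowhere dense}
Each set $\mathcal B\subset\mathcal M(K)$, and each set $\mathcal B'\subset\mathcal D$, is nowhere dense.
\end{lemma}
\begin{proof}
These sets are locally closed, so it is enough to show that they have empty interior. Suppose one of them has an interior point, and apply Proposition~\ref{perturbation} there. After shrinking $P$, the entire family lies in the set. For each $a\in P$ we thus have a point $x_a$ and a direction $e_a$ as in \eqref{bad}.

For a small dyadic number $\lambda$, define the tubes
    \[T_a=\Big\{x_a+he_a+\xi:|h|\leq\lambda^{5/6},\ |\xi|\leq\frac{\delta\lambda}{2\Lambda}\Big\}.\]
They lie in $B_{2\delta}$ and have volume at least $c\lambda^{n+5/6}$. From now on $c$ and $C$ may depend on anything except $\lambda$, $a$ and $a'$.

We claim that if $p\in T_a$, then $u_a$ is $\delta_0$-cylindrical at $(p,r)$ for all $r\in[\lambda,1]$. Let $|x|\leq r$. We move from $x_a$ to $p$ in two steps, using \eqref{bad} in the direction $e_a$ and the Hessian bound in the direction $\xi$. This gives
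    \begin{align*}
    &\big|u_a(p+x)-u_a(p)-u_a(x_a+x)+u_a(x_a)\big|\\
    &\qquad\leq2N\lambda^{5/6}(\lambda^{5/6}+r)^{3/2}+\tfrac12\delta\lambda r\\
    &\qquad\leq\big(6N\lambda^{1/12}+\tfrac12\delta\big)r^2.
    \end{align*}
For small $\lambda$ the right side is at most $\delta r^2$, and the claim follows.

Now suppose that $a\neq a'$ and $p\in T_a\cap T_{a'}$. We apply Proposition~\ref{growth} to $u_a$ and $u_{a'}$ on $B(p,1)$, where their metrics agree. We have $B(p,1)\subset B_{3/2}$ and $B_{r_1/2}\subset B(p,r_1)$. So \eqref{start} follows from \eqref{two bounds} and \eqref{r1}, and we obtain
    \[\osc_{B(p,\lambda)}(u_a-u_{a'})\geq c\lambda^{1+\varepsilon}|a-a'|.\]
Both solutions are $\delta_0$-cylindrical at $(p,\lambda)$, so the left side is at most $C\lambda^2$. Consequently,
    \[T_a\cap T_{a'}\neq\emptyset\quad\Longrightarrow\quad|a-a'|\leq C\lambda^{1-\varepsilon}.\]

The ball $P$ contains at least $c\lambda^{-(n+1)(1-\varepsilon)}$ points whose mutual distances exceed $C\lambda^{1-\varepsilon}$. The corresponding tubes are disjoint, so their total volume is at least
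    \[c\lambda^{-(n+1)(1-\varepsilon)+n+5/6}=c\lambda^{-1/15}.\]
This tends to infinity as $\lambda\to0$. Since all of the tubes lie in $B_1$, we have a contradiction.
\end{proof}

There are countably many sets $\mathcal B$ in $\mathcal M(K)$, so the complement of their union is residual. For a metric in this complement, every critical point of $u$ is nondegenerate. By Proposition~\ref{isolated} the critical set is discrete. It is also compact, and hence finite. This proves Theorem~\ref{metric}.

In the same way, if $K\in\mathcal D$ lies in none of the sets $\mathcal B'$, then all singular points at the first singular time are nondegenerate. They are therefore isolated in spacetime and finite in number. The rest of Theorem~\ref{euclidean} is proved in the next section.

\section{The nondegenerate case}

Consider a singular point at the first singular time of a flow in $\R^{n+1}$. We place it at the origin and normalise so that $u(0)=0$. The blow-up $U$ is unique \cite{CM_unique}, and we assume $k\geq1$. Put $r=e^{-\tau/2}$ and $R=\sqrt{2m}$. On compact sets, for large $\tau$, the rescaled flow $r^{-1}\{u=r^2\}$ is a graph $\rho=R+\phi$ over $\mathcal C=\R^k\times S^m(R)$.

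The normal form theorem of Sun and Xue \cite{SX} states that, after a rotation of $\R^k$, there is a set $I\subset\{1,\dots,k\}$ such that
    \begin{equation}\label{normal form}
    \tau\phi\to\frac R4\sum_{i\in I}(z_i^2-2)\qquad\text{as }\tau\to\infty.
    \end{equation}
The convergence holds in a Gaussian Sobolev norm, and hence locally smoothly by interior estimates. They call the singularity nondegenerate if $I=\{1,\dots,k\}$.

\begin{proposition}
If $0$ is a nondegenerate critical point of $u$, then $I=\{1,\dots,k\}$.
\end{proposition}
\begin{proof}
We first obtain polynomial bounds. By \eqref{normal form}, we have $|u-U|\leq C_\varepsilon r^2/|\log r|$ on $B_r\setminus N_{\varepsilon r}$. Apply Lemma~\ref{localisation} to $u$ and $U$, in both orders, with $\varepsilon$ small and fixed. For $\omega(r)=\osc_{B_r}(u-U)$ and small $r$, this gives
    \[\omega(r/4)\leq\frac{Cr^2}{|\log r|}+\frac{\omega(r)}{32}.\]
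Iterating, we find $\omega(r)\leq Cr^2/|\log r|$. Interior estimates for \eqref{linear} now show that $\phi$ is defined for $|z|\leq2\log\tau$. In this region $\phi$ and its derivatives up to third order are bounded by $C(1+|z|)^2/\tau$.

Let $e\in\R^k$ be a unit vector, and put $\xi=\partial_e\phi$ and $\beta=\omega_e(r)/r$. Differentiating the identity $u(rz,ry)=r^2$ along the graph shows that
    \[\xi=-\frac{\partial_eu}{\partial_\rho u}(rz,ry).\]
Proposition~\ref{isolated} gives $\omega_e(2r')\leq2^{3/2}\omega_e(r')$ for all small dyadic $r'$. Together with interior estimates, it has two consequences, both uniform in $e$. First, $\xi/\beta$ and its first two derivatives are bounded by $C(1+|z|)^{3/2}$ for $|z|\leq\log\tau$. Second, $\xi/\beta$ differs by $o(1)$ in $C^2_{\mathrm{loc}}$ from a linear function of $(z,y)$ whose norm is bounded above and below.

The graph function satisfies
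    \[\partial_\tau\phi=\Delta_{\mathcal C}\phi-\tfrac12z\cdot\nabla\phi+\phi-\frac1R\Big(\tfrac12\phi^2+2\phi\Delta_\theta\phi+|\nabla_\theta\phi|^2\Big)+\mathcal N.\]
Here $\theta$ refers to the factor $S^m(R)$, and $\mathcal N$ is a smooth function of $(\phi,\nabla\phi,\nabla^2\phi)$ which vanishes to third order. Differentiating in the direction $e$ gives
    \[\partial_\tau\xi=\Delta_{\mathcal C}\xi-\tfrac12z\cdot\nabla\xi+\tfrac12\xi-\frac\phi R(\xi+2\Delta_\theta\xi)+\mathcal E.\]
The limit in \eqref{normal form} is independent of $\theta$. Therefore $\tau\mathcal E/\beta$ tends to zero locally uniformly, and it is bounded by a polynomial in $|z|$ for $|z|\leq\log\tau$.

Cut off $\xi$ between $|z|=\frac12\log\tau$ and $|z|=\log\tau$, and project it onto the span of the functions $z_i$ and $y_j$ in $L^2(\mathcal C,e^{-|z|^2/4})$. Write the vector of coefficients as $b=(b_I,b')$, where $b_I$ consists of the coefficients of $z_i$ with $i\in I$. Then $b$ is linear in $e$, its norm is comparable to $\beta$, and $|b|\leq C/\tau$. The errors due to the cutoff are $o(\beta/\tau)$.

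The self-adjoint operator $\Delta_{\mathcal C}-\frac12z\cdot\nabla+\frac12$ annihilates $z_i$ and $y_j$, and we have $y_j+2\Delta_\theta y_j=0$. Also, the projection of $(z_i^2-2)z_l$ is $4\delta_{il}z_l$. Using \eqref{normal form} and dominated convergence, we conclude that
    \[\frac{db_I}{d\tau}=-\frac{b_I}{\tau}+o\Big(\frac{|b|}{\tau}\Big),\qquad\frac{db'}{d\tau}=o\Big(\frac{|b|}{\tau}\Big),\]
uniformly in $e$.

Suppose that $|I|<k$. Fix a large $\tau_0$, and choose $e$ so that $b_I(\tau_0)=0$. Then $b'(\tau_0)\neq0$. The differential equations preserve the inequality $|b_I|\leq|b'|$, and so they imply $|b'|\geq c\tau^{-1/2}$ for all $\tau\geq\tau_0$. This contradicts $|b|\leq C/\tau$.
\end{proof}

The proof of Theorem~\ref{euclidean} is now complete.

\end{document}
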